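\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\w}{\omega}
\newcommand{\zbar}{\overline{z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Fhat}{\widehat{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\dlog}{\operatorname{dlog}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}

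\begin{document}

\title{Hyperbolic 3-Manifolds Determined by Their Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An orientable hyperbolic 3-manifold is {\em determined by its volume} if no other orientable hyperbolic 3-manifold has the same volume. The known examples have volume less than $2.03$. In this paper we show that there are closed examples of arbitrarily large volume. They are obtained by Dehn filling link complements built from regular ideal octahedra, and they have positive upper density among the fillings of each of these link complements.
\end{abstract}

\maketitle

\section{Introduction}

By a {\em hyperbolic manifold} we mean a connected, orientable, complete hyperbolic 3-manifold of finite volume. Denote by $N(v)$ the number of isometry classes of hyperbolic manifolds of volume $v$. J{\o}rgensen and Thurston \cite{thurston} proved that $N(v)$ is always finite. A hyperbolic manifold $Y$ is {\em determined by its volume} if $N(\vol Y)=1$.

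Coverings and mutations produce many manifolds with the same volume, and $N(v)$ grows at least factorially along suitable sequences. (See \cite{hodgson-masai,millichap}.) Exact values of $N$ are harder to obtain, as every hyperbolic manifold has to be accounted for. Gabai, Meyerhoff and Milley \cite{gmm} showed that the Weeks manifold is determined by its volume. Hodgson and Masai \cite{hodgson-masai} showed the same for infinitely many Dehn fillings of the figure eight knot complement. These results rest on the classification of manifolds of very small volume, such as \cite{cao-meyerhoff}, and to our knowledge all known examples have volume less than $2.03$. This leaves open the question of whether $N(v)$ tends to infinity as $v$ tends to infinity through the set of volumes. We show that it does not.

\begin{bigtheorem}
\label{thm:main}
There are closed hyperbolic manifolds of arbitrarily large volume that are determined by their volume.
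\end{bigtheorem}

The examples are Dehn fillings of explicit manifolds. Suppose that $\Delta$ is a simplicial triangulation of a closed, connected, orientable 3-manifold with $b$ tetrahedra. Assume that it is {\em flag}, which means that every set of pairwise adjacent vertices spans a simplex. All barycentric subdivisions are flag. In Section~\ref{sec:model} we recall how $\Delta$ determines a hyperbolic manifold $M_\Delta$, which is one of the fundamental shadow link complements of Costantino and D.~Thurston \cite{costantino-thurston}. Its volume is $2bv_8$, where $v_8=3.66\ldots$ is the volume of the regular ideal octahedron. It has one cusp for each edge $e$ of $\Delta$, and the homology of this cusp has a preferred basis $\mu_e,\lambda_e$.

For positive integers $d$ and $H$, let $S_d(H)$ be the set of tuples $s=(p_e\mu_e+q_e\lambda_e)_e$ such that, for every edge $e$,
$$
H\le p_e,q_e\le 2H,\quad \gcd(p_e,q_e)=1 \quad\text{and}\quad d\mid q_e.
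$$
Denote the corresponding closed Dehn filling by $M_\Delta(s)$.

\begin{bigtheorem}
\label{thm:density}
For each such $\Delta$ there is a positive integer $d$ such that
$$
\limsup_{H\to\infty}\frac{\#\{s\in S_d(H): M_\Delta(s)\text{ is determined by its volume}\}}{\#S_d(H)}=1.
$$
\end{bigtheorem}

The proof is not effective. It does not produce a value of $d$ or a particular tuple $s$.

\subsection{Overview}

Set $M=M_\Delta$. A manifold with the same volume as a long filling $M(s)$ is itself a long filling $M'(s')$ of a manifold $M'$ with $\vol M'=\vol M$. No list of the possible $M'$ is available, so we have to reconstruct $M'$ from the equality of volumes.

The first step is arithmetic and applies to every cusped manifold $M$. In Section~\ref{sec:coincidences} we show that if there are enough equalities $\vol M(s)=\vol M'(s')$, then some of them come from a rational linear map between the deformation spaces of $M$ and $M'$. We call such a map a {\em correspondence}. For two fillings of the same one-cusped manifold, Jeon conjectured that equal volumes always have a linear explanation, and Jeon and Oh proved this for the complex volume; see \cite{jeon,jeon-oh}. Our argument combines Runge's method with an Ax--Schanuel inequality for iterated integrals of length two. Both tools are set up in Section~\ref{sec:asymptotic}. The number $\pi$, which occurs in the Dehn filling equations, costs one unit of transcendence degree. We recover it by using two equalities at once.

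The second step is geometric. The condition $d\mid q_e$ forces the correspondence to preserve cone angles along the curves $\mu_e$. In Section~\ref{sec:cone} we show that the length of the singular locus, as a function of the cone angle, detects embedded pairs of pants. So $M'$ contains as many of these as $M$ does. This number is the maximum permitted by Miyamoto's volume inequality \cite{miyamoto}. In Section~\ref{sec:rigidity} we use the case of equality to identify $M'$ with $M$ and $s'$ with $s$. The theorems are deduced in Section~\ref{sec:proof}.

\subsection{A note to the reader}

Background on Dehn filling can be found in \cite{thurston,neumann-zagier,benedetti-petronio}, and on cone manifolds in \cite{boileau-porti,kojima}. The results that we quote from these sources are stated in Sections~\ref{sec:deformations} and \ref{sec:cone}. Sections~\ref{sec:asymptotic} and \ref{sec:coincidences} can be read independently of Sections~\ref{sec:cone}--\ref{sec:rigidity}.

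\subsection{Conventions}

Isometries are allowed to reverse orientation. A {\em slope} on a cusp is a primitive element of its first homology. The symbol $\infty$ indicates a cusp that is not filled. Homology classes are written as row vectors and holonomies as column vectors.

\section{Deformation spaces}
\label{sec:deformations}

Suppose that $M$ is an oriented hyperbolic manifold whose set of cusps $E$ has $k\ge 1$ elements. For each $e\in E$, choose a basis $\mu_e,\lambda_e$ of the homology of the cusp for which the cusp shape has positive imaginary part. Denote the logarithms of their holonomies by $u_e$ and $v_e$, and set $z_e=(u_e,v_e)^T$. Give $(\C^2)^E$ the symplectic form
$$
\w(z,\tilde z)=\sum_e (u_e\tilde v_e-v_e\tilde u_e).
$$
We need the following standard facts. See \cite[Ch.~4--6]{thurston}, \cite{neumann-zagier} and \cite[Ch.~E]{benedetti-petronio}.

\begin{enumerate}[(D1)]

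\item The small deformations of the complete structure are parametrized by a Lagrangian germ $X\subset(\C^2)^E$ at $0$. It is given by equations $v_e=u_e\tau_e(u)$, where $\tau_e$ is holomorphic and even in each variable, and $\tau_e(0)$ is the cusp shape.

\item Each $\exp v_e$ is algebraic over the field generated over $\Q$ by the $k$ functions $\exp u_e$. In particular, the Taylor series of $v_e$ has only finitely many Galois conjugates, so that its coefficients lie in a number field.

\item Suppose that each $s_e$ is a sufficiently long slope or $\infty$. Then $M(s)$ is hyperbolic. It corresponds to a point $z\in X$ with $s_ez_e=2\pi i$ when $s_e\ne\infty$, and $z_e=0$ otherwise. One has
\begin{equation}
\label{eqn:volume}
8i\big(\vol M(s)-\vol M\big)=\w(z,\zbar)-G(z)+\overline{G(z)},
\end{equation}
where $G(z)=\int_0^z\w(z,dz)$ is integrated along $X$. Moreover,
\begin{equation}
\label{eqn:sizes}
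|u_e|\asymp|s_e|^{-1}\quad\text{and}\quad \vol M-\vol M(s)\asymp\sum_e|s_e|^{-2}.
\end{equation}

\item For small $\theta\in[0,\infty)^E$, let $z(\theta)$ be the point of $X$ with $u=i\theta$. The completion of this structure is a cone manifold. If $\theta_e>0$, the cusp $e$ is replaced by a singular geodesic with meridian $\mu_e$, cone angle $\theta_e$ and length $\ell_e(\theta):=-\Re v_e(i\theta)$.

\item The hyperbolic manifolds of volume at most a given number form a compact space in the geometric topology, on which volume is continuous. The manifolds close to a given manifold $M'$ are the $M'(s')$ in which each $s'_j$ is a long slope or $\infty$.

\end{enumerate}

\subsection{Correspondences}

Suppose that $M'$ is a second oriented hyperbolic manifold. We add a prime to all objects associated to it. Denote the complex conjugate of the germ $X$ by $\Xbar$.

A {\em correspondence} from $M$ to $M'$ consists of a set $J$ of cusps of $M'$, a map $\iota:J\to E$ and matrices $A_j\in GL_2(\Q)$, one for each $j\in J$, with the following two properties.
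\begin{enumerate}[(C1)]

\item For all $(z,w)\in X\times\Xbar$ near $0$, the germ $X'$ contains the point $z'$ defined by
$$
z'_j=
\begin{cases}
A_jz_{\iota(j)} & j\in J \text{ and } \det A_j>0,\\
A_jw_{\iota(j)} & j\in J \text{ and } \det A_j<0,\\
0 & j\notin J.
\end{cases}
$$

\item For each $e\in E$, we have $\sum_{\iota(j)=e}|\det A_j|=1$.

\end{enumerate}
The second condition implies that $\iota$ is surjective. We say that the correspondence {\em carries $s$ to $s'$} if $s'_jA_j=\pm s_{\iota(j)}$ for all $j\in J$. Nothing is required of $s'_j$ when $j\notin J$. These notions do not depend on the bases chosen for the cusps of $M'$, since a change of basis multiplies $A_j$ on the left by an element of $SL_2(\Z)$.

\section{Asymptotic numbers}
\label{sec:asymptotic}

Fix a sequence of integers $H_n\ge 2$ that tends to infinity and a non-principal ultrafilter $\cU$ on the positive integers. ``Almost all $n$'' will mean all $n$ in some element of $\cU$, and limits in $n$ are taken along $\cU$. For a sequence $x=(x_n)$ of complex numbers, set
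$$
\nu(x)=\lim\frac{-\log|x_n|}{\log H_n}\in[-\infty,\infty].
$$
The quotient of the ring $\{\nu>-\infty\}$ by the ideal $\{\nu=\infty\}$ is a field with valuation $\nu$. This is Robinson's field of asymptotic numbers \cite{lightstone-robinson}. Denote its completion by $\F$, and the class of $(H_n)$ by $H$. The field $\F$ contains $\C$, on which $\nu$ is trivial, and complex conjugation acts on it.

Call $x\in\F$ {\em small} if $\nu(x)>0$. A formal power series over $\C$ can be evaluated at small elements. If the series is convergent, then Taylor's theorem shows that the result is the class of the sequence of its values. In particular, we can speak of the small points $z$ of a germ $X$ and of the tangent space $T_zX\subset(\F^2)^E$.

In the rest of this section, $K\subset\C$ is a number field.

\begin{lemma}
\label{lem:tangent}
Suppose that $K$ contains the Taylor coefficients of the equations of $X$. If $z$ is a small point of $X$, then the vector of K\"ahler differentials $\dlog(\exp z)$ lies in $T_zX\otimes\Omega^1_{\F/K}$.
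\end{lemma}

\begin{proof}
By (D2), $\exp v_e$ is an algebraic power series in the variables $x=\exp u-1$. The algebraic power series form the henselization of $K[x]$ at the origin. So $\exp v_e$ comes from an \'etale $K[x]$-algebra. The K\"ahler differential of an element of such an algebra is given by the chain rule. Now map this algebra to $\F$.
\end{proof}

\subsection{A supply of derivations}

The next result is a form of Runge's method. Similar arguments are used for algebraic points on analytic varieties in \cite{corvaja-zannier} and \cite[\S2]{xie}.

Suppose that $x_1,\dots,x_a\in\F$ are small. Let $R$ be the image of the evaluation map $K[[T_1,\dots,T_a]]\to\F$. It is a complete noetherian local domain with residue field $K$. Denote its maximal ideal by $\m$ and its fraction field by $\Fhat$.

\begin{lemma}
\label{lem:runge}
Suppose that $x_1,\dots,x_r$ are algebraically independent over $\Q$ and that, for some positive integer $B$, each of $H^Bx_1,\dots,H^Bx_r$ is the class of a sequence of integers. Then there are $K$-derivations $D_1,\dots,D_\rho$ of $\Fhat$, where $\rho\ge r$, such that
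\begin{enumerate}
\item they satisfy the chain rule for power series over $K$ evaluated at elements of $\m$;
\item their common kernel is algebraic over $K$;
\item their restrictions to $K(x_1,\dots,x_a)$ are linearly independent over $\Fhat$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\rho=\dim R$. Suppose that $P\in\Q[T_1,\dots,T_r]$ is non-zero and has degree at most $g$. Then a fixed integer multiple of $H^{Bg}P(x_1,\dots,x_r)$ is the class of a sequence of non-zero integers. So $\nu(P(x_1,\dots,x_r))\le Bg$. On the other hand, $\nu\ge h\min_l\nu(x_l)$ on $\m^h$. The polynomials of degree at most $g$ therefore inject into $R/\m^h$ for some $h=O(g)$. Since $\dim_\Q R/\m^h=O(h^\rho)$, it follows that $r\le\rho$.

By Cohen's structure theorem, $R$ is finite over a power series ring $R_0=K[[t_1,\dots,t_\rho]]$. Let $D_l$ be the extension of $\partial/\partial t_l$ to $\Fhat$. Every $\Fhat$-linear combination of the $D_l$ preserves $R$ after multiplication by a suitable non-zero element of $R$. It then takes $\m^h$ into $\m^{h-1}$ and so is continuous. This implies (1) and (3). If an element of $\Fhat$ is annihilated by every $D_l$, then so are the coefficients of its minimal polynomial over the fraction field of $R_0$. These coefficients thus lie in $K$, which proves (2).
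\end{proof}

\subsection{An Ax--Schanuel inequality}

The case $l=0$ of the following lemma is Ax's theorem \cite{ax}, and we follow his proof. A general theory of inequalities of this type is developed in \cite{bcfn}.

\begin{lemma}
\label{lem:ax}
In the situation of Lemma~\ref{lem:runge}, suppose that $\zeta=(\zeta_1,\dots,\zeta_m)$ is a tuple of $\Q$-linearly independent elements of $\m$. Set $y=\exp\zeta$. Suppose that $\beta_1,\dots,\beta_l$ are linearly independent alternating forms on $\Q^m$ and that $g_1,\dots,g_l\in\Fhat$. Assume that, for each $c$ and each $D\in\{D_1,\dots,D_\rho\}$,
$$
\beta_c(\dlog y,\dlog y)=0 \text{ in } \Omega^2_{\Fhat/K}\quad\text{and}\quad Dg_c=\beta_c(\zeta,D\zeta).
$$
Then the field $F=K(x_1,\dots,x_a,\zeta,y,g_1,\dots,g_l)$ has transcendence degree at least $\rho+m+l$ over $K$.
\end{lemma}

\begin{proof}
Consider the $m+l$ elements of $\Omega^1_{F/K}\otimes\Fhat\subseteq\Omega^1_{\Fhat/K}$ given by
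$$
\phi=(\phi_1,\dots,\phi_m)=\dlog y-d\zeta\quad\text{and}\quad \eta_c=dg_c-\beta_c(\zeta,d\zeta+2\phi).
$$
They vanish on each $D$. By Lemma~\ref{lem:runge}(3), it suffices to show that they are linearly independent over $\Fhat$.

We have $d\phi=0$ and
$$
d\eta_c=\beta_c(\phi,\phi)-\beta_c(d\zeta+\phi,d\zeta+\phi)=\beta_c(\phi,\phi).
$$
Cartan's formula now shows that the Lie derivative along each $D$ annihilates all $m+l$ forms. Suppose that some subset of them is dependent. Choose a shortest relation with one coefficient equal to 1. Its Lie derivatives are shorter relations. So its coefficients lie in the common kernel of the $D$, and are algebraic over $K$.

Suppose first that there is such a relation among the $\phi_h$. Then a non-trivial combination of the $\dlog y_h$ with algebraic coefficients is exact. By \cite[Lem.~4]{ax}, a non-trivial combination of the $\dlog y_h$ with integer coefficients is then zero. The same combination of the $\zeta_h$ is annihilated by each $D$. It is thus both algebraic and small, and so is zero. This is a contradiction, so the $\phi_h$ are independent.

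Finally, suppose that $\sum\kappa_c\eta_c+\sum\kappa'_h\phi_h=0$, with algebraic coefficients. Applying $d$ gives $(\sum\kappa_c\beta_c)(\phi,\phi)=0$. The independence of the $\phi_h$ implies that $\sum\kappa_c\beta_c=0$. So all $\kappa_c$ vanish, and then so do all $\kappa'_h$.
\end{proof}

\section{Coincidences of volume}
\label{sec:coincidences}

Fix $M$ as in Section~\ref{sec:deformations}, and $H$ and $\cU$ as in Section~\ref{sec:asymptotic}. Suppose that $C$ is a positive integer. A {\em coincidence of scale $C$} consists of an oriented hyperbolic manifold $M'$ with $\vol M'=\vol M$ and sequences of fillings $M(s(n))$ and $M'(s'(n))$ such that
\begin{enumerate}
\item $\vol M(s(n))=\vol M'(s'(n))$ for almost all $n$;
\item both entries $p_e(n),q_e(n)$ of each slope $s_e(n)$ lie in $[H_n^C,2H_n^C]$;
\item the $k$ elements $q_e/p_e$ of $\F$ are algebraically independent over $\Q$;
\item for each cusp $j$ of $M'$, $s'_j(n)$ is a slope or $\infty$, and tends to $\infty$.
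\end{enumerate}
It is {\em linear} if some correspondence from $M$ to $M'$ carries $s(n)$ to $s'(n)$ for almost all $n$.

\begin{theorem}
\label{thm:linear}
Suppose that, for each positive integer $C$, we are given a coincidence of scale $C$. Then at least one of them is linear.
\end{theorem}

We will attach a non-negative integer, the defect, to each coincidence. The theorem follows from Propositions~\ref{prop:two} and \ref{prop:zero} below.

\subsection{The defect}

Consider a coincidence of scale $C$. By (\ref{eqn:sizes}), each $|s'_j(n)|$ is at least a constant times $H_n^C$. So the fillings define small points $z$ of $X$ and $z'$ of $X'$, all of whose coordinates have valuation at least $C$.

Let $J$ be the set of cusps $j$ of $M'$ for which $|s'_j(n)|$ is bounded by a fixed power of $H_n$ for almost all $n$. If $j\in J$, then $s'_j$ defines an element of $\F^2$. If $j\notin J$, then $z'_j=0$ in $\F^2$. We discard these coordinates and regard $z'$ as a point of the Lagrangian germ $X'_J\subset(\C^2)^J$ obtained by setting them to zero.

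Set $V=V_M\oplus V_{M'}$, where $V_M$ has two summands $\Q^2$ for each $e\in E$, and $V_{M'}$ has two for each $j\in J$. We index these summands by $\alpha=(e,\pm)$ and $\alpha=(j,\pm)$. Then
$$
Z=(z,\zbar,z',\zbar')\in V_\F\quad\text{is a point of}\quad \cX=X\times\Xbar\times X'_J\times\Xbar{}'_J.
$$
The germ $\cX$ is Lagrangian for the form $\beta=\w\oplus(-\w)\oplus(-\w')\oplus\w'$. Let $\cG$ be the primitive of $\beta(Z,dZ)$ on $\cX$ that vanishes at $0$. By (\ref{eqn:volume}), the equality of volumes becomes
\begin{equation}
\label{eqn:relation}
\cG(Z)=\w(z,\zbar)-\w'(z',\zbar').
\end{equation}
Write $s_\alpha=(p_\alpha,q_\alpha)$ for the slope on the cusp that underlies $\alpha$. The filling equations become
\begin{equation}
\label{eqn:filling}
s_\alpha Z_\alpha=\pm2\pi i.
\end{equation}

Let $L$ be the smallest subspace of $V$ with $Z\in L_\F$. Its dimension $m$ equals that of the $\Q$-span $\Lambda\subset\F$ of the coordinates of $Z$. Set
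$$
T=T_Z\cX,\quad S_\alpha=\ker s_\alpha\subset\F^2\quad\text{and}\quad S=\bigoplus_\alpha S_\alpha.
$$
The tangent space $T_0$ of $\cX$ at the origin is the direct sum of lines $T_\alpha\subset\C^2$, where $T_\alpha$ is spanned by $(1,\tau_\alpha)^T$ and $\tau_\alpha$ is a cusp shape or its conjugate.

We claim that $S\cap T=0$. The component at $\alpha$ of a non-zero vector in $T$ has the form $(\xi_\alpha,\tau_\alpha\xi_\alpha+\epsilon_\alpha)^T$, where $\nu(\epsilon_\alpha)>\min_\gamma\nu(\xi_\gamma)$. Since $\tau_\alpha$ is not real, $\nu(p_\alpha+q_\alpha\tau_\alpha)\le\nu(q_\alpha)$. So $s_\alpha$ does not annihilate this component when $\nu(\xi_\alpha)$ is minimal. This proves the claim.

Set $\kappa=\trdeg\Q(\exp Z)$. Linear relations over $\Z$ between the coordinates of $Z$ give multiplicative relations between their exponentials. Together with Lemma~\ref{lem:tangent}, this shows that $\dlog(\exp Z)$ takes values in $L_\F\cap T$. Consequently
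\begin{equation}
\label{eqn:kappa}
\kappa\le\dim(L_\F\cap T)\le m-\dim(L_\F\cap S).
\end{equation}
Set $l=0$ if $L$ is isotropic for $\beta$, and $l=1$ otherwise. The {\em defect} of the coincidence is
$$
\big(m-\dim(L_\F\cap S)-\kappa\big)+l.
$$
Both terms are non-negative.

\subsection{Two coincidences}

\begin{proposition}
\label{prop:two}
Fix a coincidence of scale $1$. If $C$ is sufficiently large, then the sum of its defect and the defect of any coincidence of scale $C$ is at most $1$.
\end{proposition}

\begin{proof}
We distinguish the two coincidences by subscripts $c=1,2$. The valuation takes only finitely many values on the non-zero elements of the finite dimensional space $\Lambda_1$. Take $C$ larger than all of them. Since $\nu\ge C$ on $\Lambda_2$, we have $\Lambda_1\cap\Lambda_2=0$.

Let $K$ be a number field that contains $i$ and the Taylor coefficients of the equations of $\cX_1$ and $\cX_2$. Let $F_0$ be the field generated over $K$ by $H$ and the $p_\alpha$ and $q_\alpha$ of both coincidences. Denote its transcendence degree by $r$. Choose $B$ so large that
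$$
H^{-1},\quad p_\alpha H^{-B},\quad q_\alpha H^{-B}
$$
are all small. These elements generate $F_0$, so $r$ of them are algebraically independent. Apply Lemma~\ref{lem:runge} to the list that consists of these elements, $\pi H^{-1}$ and the coordinates of $Z_1$ and $Z_2$. Set
$$
F=F_0(\pi,Z_1,Z_2,\exp Z_1,\exp Z_2).
$$
By (\ref{eqn:filling}), $Z_c$ lies in an affine space of dimension $\dim(L_{c,\F}\cap S_c)$ that is defined over $F_0(\pi)$. So
$$
\trdeg F\le r+1+\sum_{c=1}^2\big(\dim(L_{c,\F}\cap S_c)+\kappa_c\big).
$$

Choose a basis $\zeta$ of $\Lambda_1\oplus\Lambda_2$ from among the coordinates of $Z_1$ and $Z_2$. These coordinates identify $L_1\oplus L_2$ with $\Q^{m_1+m_2}$. Denote the pullback of $\beta|_{L_c}$ to this space by $\beta_c$. The $l_1+l_2$ non-zero forms among $\beta_1$ and $\beta_2$ are linearly independent, as they come from different summands. Since $T_c$ is Lagrangian, Lemma~\ref{lem:tangent} implies that $\beta_c(\dlog y,\dlog y)=0$, where $y=\exp\zeta$. By the chain rule, $g_c:=\cG_c(Z_c)$ satisfies $Dg_c=\beta_c(\zeta,D\zeta)$. By (\ref{eqn:relation}), it lies in $F$. Lemma~\ref{lem:ax} now gives
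$$
\trdeg F\ge r+m_1+m_2+l_1+l_2.
$$
The result follows by comparing the two bounds.
\end{proof}

\subsection{Coincidences of defect zero}

\begin{proposition}
\label{prop:zero}
A coincidence of defect zero is linear.
\end{proposition}

\begin{proof}
By assumption, $L$ is isotropic and both inequalities in (\ref{eqn:kappa}) are equalities.

{\em Step 1: Two decompositions of $L_\C$.}
A minor of a matrix of power series that is non-zero at the origin is non-zero at every small point. So $\dim(L_\F\cap T)\le\dim(L_\C\cap T_0)$. This is at most $m/2$, because $T_0\cap\overline{T}_0=0$.

A non-zero binary form over $\Z$ vanishes at only finitely many slopes, and takes integer values at the others. So each $t_\alpha:=q_\alpha/p_\alpha$ is a well defined transcendental element of $\F$. The space $S$ is defined over the field generated over $\Q$ by the $t_\alpha$. Choose two embeddings $\sigma,\sigma'$ of this field into $\C$ whose images are algebraically independent of each other. Then $\sigma t_\alpha\ne\sigma't_\alpha$ for all $\alpha$, so $S^\sigma\cap S^{\sigma'}=0$. Each of $S^\sigma$ and $S^{\sigma'}$ meets $L_\C$ in dimension $\dim(L_\F\cap S)$. So this dimension is also at most $m/2$.

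Since $\dim(L_\F\cap T)+\dim(L_\F\cap S)=m$, both equal $m/2$. Thus $\kappa=m/2$ and
\begin{equation}
\label{eqn:split}
L_\C=(L_\C\cap T_0)\oplus(L_\C\cap\overline{T}_0)=(L_\C\cap S^\sigma)\oplus(L_\C\cap S^{\sigma'}).
\end{equation}

{\em Step 2: The projection $L\to V_M$ is injective.}
The projection onto $T_0$ along $\overline{T}_0$ preserves the complexifications of $L$ and $V_{M'}$. So if $L\cap V_{M'}\ne0$, its complexification contains a non-zero $\xi\in T_0$. Write its components as $\xi_\alpha(1,\tau_\alpha)^T$. The signs in the definition of $\beta$ give
$$
\beta(\xi,\overline\xi)=2i\sum_\alpha|\xi_\alpha|^2\,|\Im\tau_\alpha|\ne0.
$$
This is impossible, as $L$ is isotropic.

{\em Step 3: The projection $L\to V_M$ is surjective.}
Denote its image by $L_M$. By (\ref{eqn:split}), $L_{M,\C}$ is preserved by the projection onto $S^\sigma$ along $S^{\sigma'}$. This acts on the two summands $(e,\pm)$ by one and the same rank one idempotent, whose image and kernel are determined by $\sigma t_e$ and $\sigma't_e$. These $2k$ numbers are algebraically independent and $L_M$ is defined over $\Q$. So $L_{M,\C}$ is preserved whichever rank one idempotent we use for each $e$.

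The differences of rank one idempotents generate the algebra of $2\times2$ matrices. By varying one idempotent at a time, we see that $L_M=\bigoplus_e L_e$, where $L_e\subseteq\Q^2\oplus\Q^2$ is stable under the diagonal action of this algebra. If $L_e$ were a proper subspace, then $z_e$ and $\zbar_e$ would be linearly dependent. But their determinant is $-2i|u_e|^2\Im\tau_e(u)$, which is non-zero in $\F$. So $L_M=V_M$.

{\em Step 4: The matrices $A_j$.}
We now know that $m=4k$ and that $L$ is the graph of a linear map $\varphi:V_M\to V_{M'}$. Since $L$ meets both $T_0$ and $S$ in dimension $2k$, each $2\times 2$ block $\varphi_{\gamma\alpha}$ of $\varphi$ takes $T_\alpha$ into $T_\gamma$ and $S_\alpha$ into $S_\gamma$. The first property implies that every non-zero block is invertible, because the lines $T_\alpha$ and $T_\gamma$ are not real.

Fix $\gamma$. Some $\varphi_{\gamma\alpha}$ is non-zero, since $Z_\gamma\ne0$ by (\ref{eqn:filling}). Suppose that $\varphi_{\gamma\alpha'}$ is also non-zero, where $\alpha'\ne\alpha$. The rational matrix $\varphi_{\gamma\alpha}^{-1}\varphi_{\gamma\alpha'}$ takes $S_{\alpha'}$ to $S_\alpha$. As the $t_e$ are algebraically independent, $\alpha$ and $\alpha'$ must come from the same cusp. The matrix then fixes a line of transcendental slope, and so is scalar. But it also takes $T_{\alpha'}=\overline{T}_\alpha$ to $T_\alpha$, which is a contradiction.

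So, for each $j\in J$, there are $e=\iota(j)$ and $A_j\in GL_2(\Q)$ such that $z'_j=A_jz_e$ or $z'_j=A_j\zbar_e$. Since all cusp shapes lie in the upper half plane, $\det A_j$ is positive in the first case and negative in the second. The remaining blocks of $\varphi$ are obtained by conjugating these equations. Condition (C2) is now the statement that $\beta$ vanishes on the part of $L$ that lies over the summand $(e,+)$.

The row vectors $s'_jA_j$ and $s_e$ have the same kernel. By (\ref{eqn:filling}), they are equal up to sign in $\F^2$. They are classes of sequences of rational vectors with bounded denominators. So $s'_j(n)A_j=\pm s_e(n)$ for almost all $n$.

{\em Step 5: Condition {\rm (C1)}.}
Use the $2k$ functions $x_\alpha=\exp u_\alpha-1$ as coordinates on $X\times\Xbar$. By Lemma~\ref{lem:tangent} and Step~4, $\exp Z$ is algebraic over the field generated by their values at $(z,\zbar)$. Since $\kappa=2k$, these values are algebraically independent.

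The formula in (C1) expresses the coordinates $u'_j,v'_j$ as power series in $x$. We have to show that
$$
h_j(x):=\exp v'_j-\exp\big(u'_j\tau'_j(u')\big)
$$
is zero for each $j\in J$. By (D2), $h_j$ is an algebraic power series over a number field $K$. It vanishes at $(z,\zbar)$. If it were non-zero, it would satisfy a polynomial equation over $K[x]$ with non-zero constant term. That term would vanish at $(z,\zbar)$, contrary to algebraic independence.
\end{proof}

\section{Cone deformations and pairs of pants}
\label{sec:cone}

Suppose that $M$ is any cusped hyperbolic manifold, with bases chosen as in Section~\ref{sec:deformations}. Let $\widehat M$ be the closed manifold obtained by filling all of the $\mu_e$, and let $\Sigma$ be the union of the cores. We consider hyperbolic cone structures on $(\widehat M,\Sigma)$, where a cone angle of zero signifies a cusp. We will use three results.

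\begin{enumerate}[(K1)]

\item (Hodgson--Kerckhoff \cite{hodgson-kerckhoff}.) Near a structure whose cone angles lie in $[0,2\pi)$, the cone structures are parametrized by their cone angles. The holonomy depends real analytically on the angles.

\item (Kojima \cite{kojima}; see also \cite[Thms.~1.1--1.3]{yoshida}.) A structure with angles $\theta\in[0,\pi]^E$ is determined by $\theta$. It belongs to a continuous family of structures whose angles run through $\prod_e[0,\theta_e]$.

\item (Boileau--Porti \cite[Ch.~I, Thm.~A and Prop.~1]{boileau-porti}.) Suppose that the angles of a sequence of structures are positive and increase to $\theta\in(0,\pi)^E$. Then one of the following holds:
\begin{enumerate}[(a)]
\item there is a hyperbolic structure with angles $\theta$;
\item an embedded sphere meets $\Sigma$ in three points, at which the values of $\theta$ sum to $2\pi$;
\item a subsequence collapses and, after rescaling, converges to a euclidean cone structure on $(\widehat M,\Sigma)$ with angles $\theta$.
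\end{enumerate}
Collapse does not occur if every $\theta_e$ is less than $2\pi/3$.

\end{enumerate}

Suppose that $I\subseteq E$. An {\em $I$-pants} is a pair of pants, properly embedded in the compact core of $M$, each of whose boundary curves represents $\pm\mu_e$ for some $e\in I$. It is incompressible, as each of its essential simple closed curves is peripheral. By Adams' theorem \cite{adams}, it is isotopic to a totally geodesic thrice-punctured sphere.

Denote the characteristic function of $I$ by $1_I$. For small $t>0$, set
$$
\ell_I(t)=\sum_{e\in I}\ell_e(t1_I).
$$
This function depends only on the germ $X$.

\begin{proposition}
\label{prop:pants}
Suppose that $I$ is a non-empty proper subset of $E$. Then $\ell_I$ extends to a real analytic function on $(0,2\pi/3)$. The extension is unbounded if and only if $M$ contains an $I$-pants.
\end{proposition}

The proof uses the following collar estimate. Recall that a {\em turnover} is the double of a hyperbolic triangle.

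\begin{lemma}
\label{lem:collar}
Suppose that $W$ is a connected, complete, non-compact hyperbolic cone manifold whose cone angles are less than $\pi$ and whose singular locus has finite length $\ell$. Suppose that its boundary is a totally geodesic turnover $P$ of diameter $\delta$, orthogonal to the singular locus. Then $\delta\cosh(\ell/3)\ge1/2$.
\end{lemma}

\begin{proof}
Let $f$ be the distance from $P$. Let $r$ be the largest number for which $\{f<r\}$ is the warped product $P\times[0,r)$ with metric $df^2+\cosh^2\!f\,ds_P^2$. This collar contains three singular arcs of length $r$, so $r\le\ell/3$. Its inclusion extends to a map $P\times[0,r]\to W$ that takes $P\times\{r\}$ onto $\{f=r\}$. So $\{f=r\}$ has diameter at most $\delta\cosh r$.

At the image of a regular point of $P\times\{r\}$, the collar occupies an open hemisphere of directions. The space of directions at a singular point has area less than $2\pi$. So regular points have regular images, and the map extends to a local isometry on a slightly larger collar. By the maximality of $r$, two points of $P\times\{r\}$ have the same image $y$. The two sheets of the open collar at $y$ are disjoint. So two shortest paths to $P$ leave $y$ in opposite directions.

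Let $\gamma$ be a shortest path from $y$ to a regular interior point $x$, and set $h=\sinh(f\circ\gamma)$. The path $\gamma$ makes an angle of at most $\pi/2$ with one of the two paths from $y$ to $P$. So the upper right derivative of $h$ at $0$ is not positive. The interior points of $\gamma$ are regular, and a shortest path from such a point to $P$ misses the singular locus. By developing a neighbourhood of this last path, we see that $f$ is locally bounded above by the distance to a plane, with equality at the given point. Along a geodesic, the hyperbolic sine of the distance to a plane equals its own second derivative. So $h''\le h$ in the barrier sense, and therefore
$$
\sinh f(x)\le\sinh r\,\cosh d(y,x).
$$
By continuity, this holds for all $x\in W$.

Since $W$ is not compact, there is a point $x$ with $f(x)=r+1$. It satisfies $d(y,x)\le1+\delta\cosh r$. Thus
$$
\cosh(1+\delta\cosh r)\ge\frac{\sinh(r+1)}{\sinh r}>\exp(1)>\cosh(3/2),
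$$
from which the estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pants}]
Start from the complete structure and increase all cone angles at the same rate. By (K1) and (K3), every common value less than $2\pi/3$ is attained. By (K2), there is a unique structure for each $\theta\in[0,2\pi/3)^E$. Denote the one with angles $t1_I$ by $M_t$. The length of its singular locus is real analytic in $t\in(0,2\pi/3)$ by (K1), and agrees with $\ell_I(t)$ for small $t$ by (D4).

Suppose that there is no $I$-pants. Set $\theta_e=2\pi/3$ if $e\in I$, and $\theta_e=2\pi/5$ otherwise. Apply (K3) to the structures with angles $(1-1/n)\theta$. Case (b) would produce an $I$-pants. Since $I\ne E$, case (c) would produce a closed euclidean 3-orbifold with a rotation of order 5, which the crystallographic restriction forbids. So there is a hyperbolic structure with angles $\theta$. By (K2), the family $M_t$ extends continuously to $t=2\pi/3$. Thus $\ell_I$ is bounded.

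Now suppose that $P$ is an $I$-pants. We claim that, for all $t\in[0,2\pi/3)$, it is realized in $M_t$ by an embedded totally geodesic surface $P_t$ orthogonal to the singular locus. This holds when $t=0$. It is enough to show that the condition is open and closed.

The restriction of the holonomy to $\pi_1(P)$ lifts to $SL_2(\C)$ with all three boundary traces equal to $-2c$, where $c=\cos(t/2)$. The commutator of two generators has trace $2+4(2c-1)(c+1)^2$, which exceeds 2. So this representation is irreducible and conjugate into $SL_2(\R)$. It thus preserves a plane, which varies continuously with $t$. The developing map also varies continuously. Over a compact core of $M$, the surface therefore persists as part of the inverse image of this plane. It extends across the tubes about the singular locus by meridional discs, since the plane is orthogonal to the axes of the boundary rotations. So the condition is open. A limit of the embedded turnovers $P_t$ is an immersed totally geodesic turnover with no transverse self-intersections. It covers its image, and the degree is 1 because $\chi(P)=-1$. So the condition is also closed, and the claim follows.

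Cut $M_t$ along $P_t$. Since $I\ne E$, some component has a cusp. If this component has two boundary components, double it along one of them. We obtain a cone manifold $W$ as in Lemma~\ref{lem:collar} with $\ell\le2\ell_I(t)$. The turnover $P_t$ is the double of an equilateral triangle with angles $t/2$, so its diameter tends to $0$ as $t\to2\pi/3$. The lemma implies that $\ell_I(t)\to\infty$.
\end{proof}

\section{The manifold associated to a triangulation}
\label{sec:model}

Suppose that $\Delta$ is a flag triangulation of a closed, connected, orientable 3-manifold. Denote its set of edges by $E$ and the number of tetrahedra that contain $e\in E$ by $\val(e)$. If $\Delta$ has $b$ tetrahedra, then it has $2b$ triangles and $\sum_e\val(e)=6b$.

The midpoints of the edges of a tetrahedron $\sigma$ span an octahedron. Remove its vertices and give it the metric of a regular ideal octahedron $O_\sigma$. Its ideal vertices are labelled by the edges of $\sigma$, and its dihedral angles are right angles. Colour black the four faces that lie in the boundary of $\sigma$, and colour the other four white. The labels of a black face are the edges of a triangle of $\sigma$. The labels of a white face are the three edges at a vertex of $\sigma$.

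The {\em block} $B_\sigma$ is the double of $O_\sigma$ along its white faces. Its boundary consists of four totally geodesic thrice-punctured spheres. Interchanging the two octahedra is an isometry of $B_\sigma$ that preserves labels and reverses orientation.

Glue the $O_\sigma$ along their black faces as they are glued in $\Delta$. Define $M_\Delta$ to be the double of the result along the white faces. It is a hyperbolic manifold of volume $2bv_8$. It is the union of the blocks $B_\sigma$, which meet along thrice-punctured spheres $P_f$, one for each triangle $f$ of $\Delta$.

The cusps of $M_\Delta$ correspond to the edges of $\Delta$. The cross section of the cusp $e$ is a rectangular torus tiled by $2\val(e)$ unit squares. Let $\mu_e$ be the class of a black curve, which has length 2, and $\lambda_e$ that of a white curve, which has length $\val(e)$. We orient them so that
\begin{equation}
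\label{eqn:shape}
\tau_e(0)=i\val(e)/2.
\end{equation}
The boundary curves of $P_f$ are the $\pm\mu_e$, where $e$ is an edge of $f$. The reflection of the double takes each $\mu_e$ to $-\mu_e$ and fixes each $\lambda_e$.

We will need Miyamoto's theorem \cite{miyamoto}; see also \cite[Thm.~5.1]{prs}. It states that a finite volume hyperbolic 3-manifold $W$ with non-empty totally geodesic boundary, possibly with cusps, satisfies
\begin{equation}
\label{eqn:miyamoto}
\vol W\ge\tfrac12v_8\,|\chi(\partial W)|,
\end{equation}
and that equality holds only if $W$ is obtained by gluing regular ideal octahedra along faces.

\begin{lemma}
\label{lem:disjoint}
Suppose that $M$ is a hyperbolic manifold with a chosen slope $\mu_e$ on each of its cusps $e\in E$. Then distinct totally geodesic $E$-pants are disjoint, and there are at most $(\vol M)/v_8$ of them.
\end{lemma}

\begin{proof}
In a small neighbourhood of a cusp, two such surfaces consist of parallel annuli. So their intersection is compact. It is therefore a union of simple closed geodesics, and a thrice-punctured sphere has none. For the second assertion, cut along the surfaces and apply (\ref{eqn:miyamoto}) to each component.
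\end{proof}

In particular, the $P_f$ are the only totally geodesic $E$-pants in $M_\Delta$. We identify each triangle with its set of edges. Proposition~\ref{prop:pants} now gives:

\begin{corollary}
\label{cor:model}
Suppose that $I$ is a non-empty subset of a triangle $f$ of $\Delta$. The function $\ell_I$ of $M_\Delta$ is unbounded on $(0,2\pi/3)$ if and only if $I=f$.
\end{corollary}

\section{Rigidity of correspondences}
\label{sec:rigidity}

In this section $M=M_\Delta$. We prove the following result.

\begin{theorem}
\label{thm:rigidity}
Suppose that $M'$ is an oriented hyperbolic manifold with $\vol M'=\vol M$. Suppose that $(J,\iota,A_j)$ is a correspondence from $M$ to $M'$ for which every $\mu_{\iota(j)}A_j^{-1}$ is a primitive integer vector. If the correspondence carries a tuple of slopes $s$ to $s'$, then $M'(s')$ is homeomorphic to $M(s)$.
\end{theorem}

For $j\in J$, we call $\iota(j)$ the {\em label} of the cusp $j$. Choose the bases of the cusps of $M'$ so that $\mu'_j=\mu_{\iota(j)}A_j^{-1}$ for all $j\in J$. Then
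$$
A_j=\begin{pmatrix}1&0\\c_j&a_j\end{pmatrix},\quad\text{where}\quad\sum_{\iota(j)=e}|a_j|=1.
$$
Differentiating (C1) at the origin and using (\ref{eqn:shape}), we obtain
\begin{equation}
\label{eqn:shape'}
\tau'_j(0)=c_j+i|a_j|\val(\iota(j))/2.
\end{equation}
Suppose that $\theta^+,\theta^-\in[0,\infty)^E$ are small. Apply (C1) to $z=z(\theta^+)$ and $w=-\overline{z(\theta^-)}$. The resulting point of $X'$ is $z'(\theta')$, where $\theta'_j=0$ when $j\notin J$, and where, for $j\in J$,
\begin{equation}
\label{eqn:lengths}
\theta'_j=\theta^\pm_{\iota(j)}\quad\text{and}\quad\ell'_j(\theta')=|a_j|\,\ell_{\iota(j)}(\theta^\pm).
\end{equation}
Here the sign is that of $a_j$.

\subsection{Decomposition of $M'$ into octahedra}

Suppose that $I$ is a non-empty subset of a triangle $f$. Then $\iota^{-1}(I)$ is a non-empty proper subset of the cusps of $M'$. Taking $\theta^+=\theta^-=t1_I$ in (\ref{eqn:lengths}) gives
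$$
\ell'_{\iota^{-1}(I)}=\ell_I.
$$
By Proposition~\ref{prop:pants} and Corollary~\ref{cor:model}, $M'$ contains an $\iota^{-1}(I)$-pants if and only if $I=f$. So, for each triangle $f$, it contains a totally geodesic thrice-punctured sphere $P'_f$ whose boundary curves are among the $\pm\mu'_j$ and whose three cusps are labelled by the three edges of $f$. These $2b$ surfaces are distinct. By Lemma~\ref{lem:disjoint}, they are disjoint.

Cut $M'$ along them to obtain a possibly disconnected manifold $W$. It has volume $2bv_8$, and $|\chi(\partial W)|=4b$. So equality holds in (\ref{eqn:miyamoto}) for every component, and $W$ is glued from $2b$ regular ideal octahedra.

Colour a face black if it lies in $\partial W$, and white otherwise. There are $8b$ black faces. Two faces of an octahedron that share an edge cannot both be black, as they meet at a right angle. Each octahedron thus has at most four black faces, and so exactly four. They alternate with the white faces, as in $O_\sigma$.

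The symmetric cross sections of the ideal vertices are $12b$ unit squares, each of which has two opposite black sides. In $W$ they are glued along their white sides to form annuli of height 1. Every cusp of $M'$ is a union of such annuli. In particular, every cusp meets some $P'_f$ and so belongs to $J$. Since the surfaces $P'_f$ have $6b$ boundary curves in all, there are $6b$ annuli. Denote their circumferences by $w_1,\dots,w_{6b}$. The number $\Im\tau'_j(0)$ is the sum of the moduli $1/w_h$ of the annuli in the cusp $j$. So (\ref{eqn:shape'}) implies that
$$
\sum_{h=1}^{6b}\frac1{w_h}=\sum_e\frac{\val(e)}2=3b,\quad\text{while}\quad\sum_{h=1}^{6b}w_h=12b.
$$
As $3b\cdot12b=(6b)^2$, equality holds in the Cauchy--Schwarz inequality. Therefore every $w_h$ equals 2.

\subsection{Identification of $M'$}

\begin{lemma}
\label{lem:isometry}
There is an orientation preserving isometry $M\to M'$ that takes the cusp $e$ to a cusp with label $e$, and each $P_f$ to $P'_f$.
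\end{lemma}

\begin{proof}
Give each ideal vertex of each octahedron of $W$ the label of its cusp. All gluings preserve labels. Each boundary component of $W$ consists of two ideal triangles and has two corners at each cusp. It is therefore the double of a triangle. So the three labels of a black face that lies on $P'_f$ are the three edges of $f$.

Consider an octahedron $O$ whose black faces lie on $P'_{f_1},\dots,P'_{f_4}$. Any two of these faces share exactly one vertex. Denote its label by $e_{gh}$. For fixed $g$, the three labels $e_{gh}$ are the three edges of $f_g$.

Suppose that two of the triangles are equal, say $f_1=f_2$. Then $f_3$ has the two edges $e_{13}$ and $e_{23}$ in common with $f_1$, so $f_3=f_1$. Similarly $f_4=f_1$. So $O$ contains all four black faces on the two sides of $P'_{f_1}$. Every octahedron that is glued to $O$ along a face, black or white, also has a black face on $P'_{f_1}$, and so equals $O$. This contradicts the connectedness of $M'$.

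So the four triangles are distinct. Write $f_1=xyz$, where $e_{12}=xy$ and $e_{13}=xz$. Then $f_2=xyw$ and $f_3=xzw'$, where $w\ne z$ and $w'\ne y$. They share the edge $e_{23}$, which forces $w=w'$. It follows that $f_4=yzw$. Since $\Delta$ is flag, $xyzw$ is a tetrahedron $\sigma$ of $\Delta$. So $O$ is isometric to $O_\sigma$ as a labelled octahedron. Call $\sigma$ the {\em type} of $O$.

The labels of a white face determine both the type of its octahedron and its position in that octahedron. So each white face of $O$ is glued to the corresponding face of another octahedron of the same type. Any two white faces of $O$ share a vertex, and the annulus there consists of two squares. So all four are glued to the same octahedron. Each component of $W$ is thus a copy of a block $B_\sigma$, and there are $b$ components. Two components of the same type would be glued to each other along all of their boundary. They would make up all of $M'$, which is impossible as $b>2$. So each type occurs exactly once.

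Since $B_\sigma$ has a reflection that preserves labels, each block of $M$ can be mapped to the corresponding block of $M'$ by an isometry that preserves both labels and orientation. Given two oriented thrice-punctured spheres with the same three distinct labels, exactly one isometry between them preserves labels and reverses orientation. The isometries of the blocks are therefore compatible with the gluings.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigidity}}

Use Lemma~\ref{lem:isometry} to identify $M'$ with $M$. Then $J=E$, the map $\iota$ is the identity and $\mu'_e=\pm\mu_e$. We may take $\lambda'_e=\pm\lambda_e$, with the same sign. Comparing (\ref{eqn:shape}) with (\ref{eqn:shape'}), we see that $c_e=0$ and $a_e=\pm1$. So if $s_e=p_e\mu_e+q_e\lambda_e$, then
$$
s'_e=\pm(p_e\mu_e+a_eq_e\lambda_e).
$$

We claim that all of the $a_e$ are equal. Any two edges of $\Delta$ are joined by a chain of edges in which consecutive terms lie in a common triangle. So if the claim fails, some triangle $f$ is the union of two non-empty sets $I^+$ and $I^-$, where $a_e=\pm1$ on $I^\pm$. Taking $\theta^\pm=t1_{I^\pm}$ in (\ref{eqn:lengths}) gives
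$$
\ell_f=\ell_{I^+}+\ell_{I^-}.
$$
By Corollary~\ref{cor:model}, the left side is unbounded on $(0,2\pi/3)$ and the right side is bounded. This proves the claim.

Consequently, either the identity or the reflection of $M$ takes every $s_e$ to $\pm s'_e$. It extends to a homeomorphism $M(s)\to M(s')$. \qed

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:density}}
\label{sec:proof}

Iterated barycentric subdivision produces flag triangulations with arbitrarily many tetrahedra. When $H$ is large, the volume of each $M_\Delta(s)$ with $s\in S_d(H)$ is close to $2bv_8$. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:density}.

To prove Theorem~\ref{thm:density}, set $M=M_\Delta$ and $k=\#E$. Call a tuple $s$ {\em bad} if $M(s)$ is hyperbolic and is not determined by its volume. Suppose that the theorem is false. Then, for each $d$, the proportion of bad tuples in $S_d(H)$ is bounded away from zero for all large $H$.

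Enumerate the non-zero polynomials over $\Z$ in $k$ variables as $Q_1,Q_2,\dots$. For fixed $d$, the cardinality of $S_d(H)$ is asymptotic to a positive multiple of $H^{2k}$. A given polynomial vanishes at the ratios $(q_e/p_e)_e$ for only $O(H^{2k-1})$ of these tuples. So, for each $n$, there is an integer $H_n>n$ with the following property: for every $H\ge H_n$, the set $S_{n!}(H)$ contains a bad tuple at whose ratios none of $Q_1,\dots,Q_n$ vanishes. Use this sequence $H_n$, and any non-principal ultrafilter, to construct $\F$.

Fix a positive integer $C$. For each $n$, choose such a tuple $s(n)\in S_{n!}(H_n^C)$, and a hyperbolic manifold $Y_n$ that has the same volume as $M(s(n))$ but is not isometric to it. A non-zero value of a fixed polynomial $Q_h$ at the ratios of $s(n)$ is bounded below, in absolute value, by a fixed power of $H_n^{-1}$. So the $q_e/p_e$ are algebraically independent in $\F$. By (D5), the $Y_n$ converge along the ultrafilter to a hyperbolic manifold $M'$ with $\vol M'=\vol M$. For almost all $n$ we have $Y_n=M'(s'(n))$, where each $s'_j(n)$ tends to $\infty$. We have thus constructed a coincidence of scale $C$.

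By Theorem~\ref{thm:linear}, this coincidence is linear for some $C$. So there is a correspondence such that, for each $j\in J$ and almost all $n$,
$$
\pm s'_j(n)=p_e(n)\,\mu_eA_j^{-1}+q_e(n)\,\lambda_eA_j^{-1},\quad\text{where } e=\iota(j).
$$
Recall that $n!$ divides $q_e(n)$ and is prime to $p_e(n)$. For large $n$, the second term on the right is integral and $p_e(n)$ is prime to the denominators of $A_j^{-1}$. So $\mu_eA_j^{-1}$ is integral. A prime that divided it would divide $s'_j(n)$ for large $n$. Since $s'_j(n)$ is primitive, so is $\mu_eA_j^{-1}$.

Theorem~\ref{thm:rigidity} now implies that $Y_n$ is homeomorphic to $M(s(n))$ for almost all $n$. By Mostow rigidity they are isometric, contrary to the choice of $Y_n$. This completes the proof. \qed

\end{document}
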